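\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{ques}[teo]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{exa}[teo]{Example}

\newcommand{\ie}{\emph{i.e.} }
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathsf{D}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\HH}[1]{\underline{\ell^{#1}H}^1}

\begin{document}

\begin{center}
\Large Vanishing of $\ell^p$-cohomology and measure equivalence
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{.5cm}
\centerline{\textsc{Abstract}}

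\begin{center}
\parbox{12cm}{\small
By a theorem of Gaboriau, the vanishing of reduced $\ell^2$-cohomology is an invariant of measure equivalence. This paper deals with the other exponents, in degree one. For every $p \in\, ]1,\infty[$, the vanishing of reduced $\ell^p$-cohomology is shown to be invariant under integrable measure equivalence; a moment of order $p$ was required so far. A moment of any order $\theta \in\, ]0,1]$ suffices, at the price of replacing $p$ by $p/\theta$. For groups with property (T) such a moment always exists: every measurable cocycle over an ergodic probability measure preserving action is cohomologous to one with polynomially decaying tails, and this characterises property (T). Consequently, among Kazhdan groups, the vanishing of the first $\ell^p$-cohomology for all $p$ is an invariant of measure equivalence, with no integrability hypothesis.
\par\medskip\noindent\emph{Mathematics Subject Classification:} 20J06 (primary), 20F65, 22D55, 37A20 (secondary).}
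\end{center}

\section{Introduction}\label{s-intro}

Let $G$ be a finitely generated group, and let $\D^p(G)$ be the space of real functions on a Cayley graph of $G$ whose gradient is $p$-summable. The first reduced $\ell^p$-cohomology of $G$ is
\[
\HH{p}(G) := \D^p(G) \big/\, \overline{\ell^p(G)+\rr}^{\,\D^p}
\]
(the conventions are gathered in Section \ref{s-def}). Its critical exponent is
\[
p(G) := \inf\{ p>1 \mid \HH{p}(G) \neq 0\} \in [1,\infty].
\]
This number is a quasi-isometry invariant. It is finite for non-elementary hyperbolic groups, where it bounds the conformal dimension of the boundary from below, see Gromov \cite[\S 8]{Gro} and Bourdon \& Pajot \cite{BP}.

Gromov \cite[0.5.E]{Gro} also introduced a measurable counterpart of quasi-isometry. A \emph{coupling} of two countable groups $G$ and $H$ is a non-zero standard measure space $(\Omega,m)$ with commuting measure preserving actions, of $H$ on the left and of $G$ on the right, which have fundamental domains of finite measure:
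\[
\Omega = \bigsqcup_{h \in H} hX = \bigsqcup_{g \in G} Yg, \qquad m(X)<\infty, \quad m(Y)<\infty .
\]
The groups are \emph{measure equivalent} if they admit a coupling. Gaboriau \cite{Gab} proved that their $\ell^2$-Betti numbers are then proportional, so that $\HH{2}(G)=0$ if and only if $\HH{2}(H)=0$. The proof rests on von Neumann dimension, which is not available for the other exponents.

\begin{ques}\label{q-main}
Let $G$ and $H$ be finitely generated and measure equivalent. If $\HH{p}(G)=0$ for a given $p$ (resp.\ for all $p \in\, ]1,\infty[$), does the same hold for $H$?
\end{ques}

Infinite amenable groups are measure equivalent to $\zz$, by Ornstein \& Weiss \cite{OW}. Question \ref{q-main} is therefore a general form of the question of Gromov on amenable groups which motivates Gournay's papers \cite{Go-trans,Go-bnd,Go-new}. The transport methods of these papers will be used here to compare two groups.

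\begin{dfn}\label{d-int}
For $x \in X$ and $g \in G$, let $\alpha(x,g) \in H$ be given by $xg \in \alpha(x,g)X$. Let $\theta>0$. A coupling of finitely generated groups is \emph{$L^\theta$ from $G$ to $H$} if $X$ can be chosen so that
\[
\forall g \in G, \quad \int_X |\alpha(x,g)|^\theta \dd m(x) < \infty ,
\]
where $|\cdot|$ is the word length. It is \emph{$L^\theta$} if this also holds with the roles of $G$ and $H$ exchanged. Groups with an $L^1$ coupling are called integrably measure equivalent, see Bader, Furman \& Sauer \cite{BFS}. \hfill $\clubsuit$
\end{dfn}

\begin{teo}\label{t-quant}
Let $G$ and $H$ be finitely generated groups, with $G$ not virtually nilpotent. Assume they have a coupling which is $L^\theta$ from $G$ to $H$, where $0<\theta \leq 1$. Then, for all $p \in\, ]1,\infty[$,
\[
\HH{p}(H) \neq 0 \quad \Longrightarrow \quad \HH{p/\theta}(G) \neq 0 .
\]
\end{teo}

\begin{cor}\label{c-L1}
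Let $G$ and $H$ be finitely generated groups.
\begin{enumerate}
\item[(a)] If they are integrably measure equivalent then, for every $p \in\, ]1,\infty[$, $\HH{p}(G)=0$ if and only if $\HH{p}(H)=0$.
\item[(b)] If they have an $L^\theta$ coupling with $0<\theta\leq 1$, then $\theta\, p(H) \leq p(G) \leq p(H)/\theta$.
\end{enumerate}
\end{cor}

The closest earlier result is due to Das \cite{Das}, who obtained (a) for non-amenable groups and $L^q$ couplings with $q \geq p$. A moment of order $p$ is what one needs in order to induce an $\ell^p$-valued cocycle to an $L^p$-space; it appears for the same reason in Marrakchi \& de la Salle \cite[\S 7]{MdlS}. Here the induced functions are averaged over the coupling before any norm is taken, and this brings the required moment down to $1$.

The interest of allowing arbitrarily small $\theta$ is that the hypothesis can then become automatic. A \emph{length function} on a group $H$ is a function $L:H \to [0,\infty[$ with $L(e)=0$, $L(h^{-1})=L(h)$ and $L(hk) \leq L(h)+L(k)$.

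\begin{teo}\label{t-auto}
Let $G$ be a countable group with Kazhdan's property (T). There exists $\theta=\theta(G) \in\, ]0,1]$ with the following property. Let $G$ act ergodically on a standard probability space $(X,m)$, preserving $m$, and let $H$ be a countable group with a length function $L$. Then every measurable cocycle $\alpha: X \times G \to H$ is cohomologous to a cocycle $\alpha'$ such that
\[
\forall g \in G, \quad \int_X L\big(\alpha'(x,g)\big)^\theta \dd m(x) < \infty .
\]
\end{teo}

This fails for every finitely generated group without property (T), already for $H=\zz$ (Example \ref{ex-conv}). Restrictions on the cocycles of Kazhdan groups are classical when the target is amenable, see Zimmer \cite[Theorem 9.1.1]{Zim}. In Theorem \ref{t-auto} nothing is assumed on the target.

Recall that property (T) is an invariant of measure equivalence (Furman \cite[Corollary 1.4]{Fur}) and implies finite generation. The two theorems combine into a statement in which integrability is no longer a hypothesis.

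\begin{teo}\label{t-kazh}
Let $G$ be a countable group with property (T) and let $H$ be measure equivalent to $G$. Then every ergodic coupling of $G$ and $H$ is $L^\theta$ for some $\theta>0$ and, for all $p \in\, ]1,\infty[$,
\[
\HH{p}(H) \neq 0 \quad \Longrightarrow \quad \HH{p/\theta(G)}(G) \neq 0 .
\]
In particular, $\HH{p}(G)$ vanishes for all $p \in\, ]1,\infty[$ if and only if $\HH{p}(H)$ does.
\end{teo}

These results do not settle Question \ref{q-main} completely. The version with a given $p$ is obtained for $L^1$ couplings. The version with all $p$ is obtained for couplings with a moment of some positive order, and for arbitrary couplings of Kazhdan groups. Higher degrees are not considered.

The proof of Theorem \ref{t-quant} (Sections \ref{s-crit} and \ref{s-quant}) borrows two tools from Gournay. One is the boundary value of a function, obtained by transporting a Dirac mass to infinity \cite{Go-bnd,Go-new}. The other is the use of bounded, pointwise convergent sequences of gradients \cite[\S 3]{Go-trans}.

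The proof of Theorem \ref{t-auto} (Section \ref{s-auto}) starts from the remark that a heavy tail has gaps. At the scale of a gap, the cocycle locally looks like a partition of $G$, and property (T) allows one to shrink the boundary of this partition by a majority vote. Local forms of property (T) obtained by compactness go back to Shalom \cite{Sha} and Fisher \& Margulis \cite{FM}. Improving a cut by averaging and rounding is an idea which Kun \cite{Kun} used for sofic approximations.

\section{Notations and preliminaries}\label{s-def}

Fix a finite symmetric generating set $S$ of $G$. The ball of radius $n$ around the identity is $B_n$, and left translations are written $\lambda_g\nu(k)=\nu(g^{-1}k)$. The edges of the Cayley graph are the pairs $(g,gs)$, indexed by $G \times S$. The gradient of $u:G \to \rr$ has components $\nabla_s u(g) = u(gs)-u(g)$, and $\D^p(G)$ is normed by $\|\nabla u\|_{\ell^p}+|u(e)|$. Point evaluations are continuous for this norm. The same notations are used for $H$, and ``$h \to \infty$'' means that $h$ leaves every finite set. The conjugate exponent of $r$ is $r'$.

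The first lemma is standard (compare Holopainen \& Soardi \cite[Lemma 4.4]{HS}).

\begin{lem}\label{l-bdd}
If $\HH{p}(H) \neq 0$, there is a function $f:H \to [0,1]$ in $\D^p(H)$ which has no limit at infinity.
\end{lem}
\begin{proof}
For $f \in \D^p(H)$, the truncations $\max(-n,\min(f,n))$ tend to $f$ in $\D^p(H)$ by dominated convergence. Hence some bounded $f$ has a non-trivial class, and it may be normalised to take its values in $[0,1]$. If $f$ tended to $c$ at infinity, the functions $\mathrm{sgn}(f-c)\max(|f-c|-\eps,0)$ would be finitely supported. They tend to $f-c$ in $\D^p(H)$ as $\eps \to 0$, so the class of $f$ would be trivial.
\end{proof}

Throughout, $P = \frac12 \delta_e + \frac{1}{2|S|}\sum_{s \in S}\delta_s$ is the law of the lazy simple random walk and $P^n$ is its $n$-th convolution power. A function $\tau:G \times S \to \rr$ is a \emph{transport pattern to infinity} if
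\[
\sum_{k \in G}\sum_{s \in S} \tau(k,s)\, \nabla_s u(k) = -u(e) \qquad \text{for all finitely supported } u .
\]

\begin{lem}\label{l-bv}
Assume $G$ is not virtually nilpotent and let $r \in\, ]1,\infty[$. There is a transport pattern to infinity $\tau \in \ell^{r'}(G \times S)$. If moreover $\HH{r}(G)=0$ then, for every $u \in \D^r(G)$, the function
\[
\widetilde u(g) := u(g) + \sum_{k,s} \tau(k,s)\, \nabla_s u(gk)
\]
is constant.
\end{lem}
\begin{proof}
By the theorems of Gromov and Varopoulos, $\|P^n\|_{\ell^\infty}$ decays faster than any power of $n$ (see Woess \cite[\S 14]{Woe}). Since $\|P^n\|_{\ell^{r'}} \leq \|P^n\|_{\ell^\infty}^{1/r}$, the function $\tau(k,s) = \frac{1}{2|S|}\sum_{n \geq 0}P^n(k)$ belongs to $\ell^{r'}$. For finitely supported $u$,
\[
\sum_{k,s}\tau(k,s)\,\nabla_s u(k) = \sum_{n \geq 0}\sum_k \big(P^{n+1}(k)-P^n(k)\big)u(k) = -u(e).
\]
For fixed $g$, the map $u \mapsto \widetilde u(g)-\widetilde u(e)$ is a continuous linear form on $\D^r(G)$. It vanishes on constants and on finitely supported functions. These span a dense subspace when $\HH{r}(G)=0$.
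\end{proof}

Let $G$ act on the right on a measure space $X$, by $(x,g) \mapsto x \cdot g$. A \emph{cocycle} is a measurable map $\alpha:X \times G \to H$ with $\alpha(x,gg') = \alpha(x,g)\alpha(x \cdot g,g')$. The cocycles \emph{cohomologous} to $\alpha$ are the
\[
\alpha^w(x,g) := w(x)^{-1}\alpha(x,g)\,w(x \cdot g), \qquad w:X \to H \text{ measurable}.
\]
Note that $(\alpha^w)^{w'}=\alpha^{ww'}$. Null sets are discarded without mention.

Given a coupling, let $\chi:\Omega \to H$ be defined by $\omega \in \chi(\omega)X$. Thus $\chi(h\omega)=h\chi(\omega)$, and the map of Definition \ref{d-int} is $\alpha(x,g)=\chi(xg)$. It is a cocycle over the measure preserving action $x \cdot g = \alpha(x,g)^{-1}xg$ of $G$ on $X \cong H \backslash \Omega$. Replacing $X$ by the fundamental domain $\{w(x)^{-1}x \mid x \in X\}$ replaces $\alpha$ by $\alpha^w$. The coupling is \emph{ergodic} if the joint action of $G$ and $H$ is, or equivalently if the action of $G$ on $X$ is. Measure equivalent groups always have an ergodic coupling \cite[Lemma 2.2]{Fur}.

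\section{A criterion for convergence at infinity}\label{s-crit}

In this section $\Omega$ is a coupling of two finitely generated groups $G$ and $H$, $r \in\, ]1,\infty[$, and $f \in \D^r(H)$ is bounded. The function $f$ defines a length function on $H$,
\[
L_{f,r}(k) := \Big( \sum_{h \in H} |f(hk)-f(h)|^r \Big)^{1/r},
\]
and the relevant integrability condition is the finiteness of
\[
K := \sum_{s \in S}\int_X L_{f,r}\big(\alpha(x,s)\big) \dd m(x) .
\]
Put $F = f \circ \chi:\Omega \to \rr$. Each $\omega \in \Omega$ gives a function $g \mapsto F(\omega g)$ on $G$. The condition $K<\infty$ gives no direct control on the energy of these functions, but it does control their averages.

Call a measurable set $A \subset \Omega$ a \emph{slice} if the sets $hA$ ($h \in H$) are pairwise disjoint and the sets $Ag$ ($g \in G$) are pairwise disjoint. Slices have finite measure. Measurable subsets of slices are slices, and so are their translates by $G$ or $H$. The countably many slices $hX \cap Yg$ cover $\Omega$.

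\begin{lem}\label{l-slice}
For a slice $A$, let $a_A(g,s) = \int_A |F(\omega gs)-F(\omega g)| \dd m(\omega)$. Then $\|a_A\|_{\ell^r(G \times S)} \leq K$.
\end{lem}
\begin{proof}
Fix $s \in S$. Let $v:G \to [0,\infty[$ satisfy $\|v\|_{\ell^{r'}} \leq 1$, and put $V = \sum_g v(g)\un_{Ag}$. The sets $Ag$ are disjoint, and each meets an $H$-orbit at most once. Hence $\sum_h V(hx)^{r'} \leq 1$ for $x \in X$. By H\"older's inequality on $H$,
\begin{align*}
\sum_g v(g)\,a_A(g,s)
&= \int_\Omega V(\omega)\,|F(\omega s)-F(\omega)| \dd m(\omega)\\
&= \int_X \sum_{h} V(hx)\, \big|f\big(h\alpha(x,s)\big)-f(h)\big| \dd m(x)\\
&\leq \int_X L_{f,r}\big(\alpha(x,s)\big) \dd m(x).
\end{align*}
Take the supremum over $v$, and then sum over $s$.
\end{proof}

Averaging might of course destroy the cohomology class. The next proposition shows that this cannot happen on all slices at once.

\begin{prop}\label{p-crit}
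Assume that $K<\infty$, that $G$ is not virtually nilpotent and that $\HH{r}(G)=0$. Then $f$ has a limit at infinity.
\end{prop}
\begin{proof}
Let $\tau$ be as in Lemma \ref{l-bv}, and put
\[
E(\omega) = \sum_{k,s}\tau(k,s)\big(F(\omega ks)-F(\omega k)\big), \qquad \widetilde F = F+E .
\]
For every slice $A$, the integrals over $A$ of the absolute values of the terms add up to
\[\tag{1}
\sum_{k,s}|\tau(k,s)|\,a_A(k,s) \;\leq\; \|\tau\|_{\ell^{r'}}K ,
\]
by Lemma \ref{l-slice}. So the series converges almost everywhere, and in $L^1(A)$.

\emph{Step 1: $\widetilde F$ is $G$-invariant.} For a slice $A$, let $u_A(g) = \int_A F(\omega g)\dd m(\omega)$. Since $|\nabla_s u_A(g)| \leq a_A(g,s)$, one has $u_A \in \D^r(G)$. By (1) for the slice $Ag$, sum and integral may be exchanged, which gives
\[
\widetilde{u_A}(g) = \int_A \widetilde F(\omega g) \dd m(\omega).
\]
By Lemma \ref{l-bv} this does not depend on $g$. Thus $\omega \mapsto \widetilde F(\omega g)-\widetilde F(\omega)$ has integral zero over every measurable subset of every slice, and it vanishes almost everywhere.

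\emph{Step 2: as $h \to \infty$, the function $y \mapsto \widetilde F(hy)-f(h)$ tends to $0$ in measure on $Y$.} The gradient of $f$ tends to $0$ at infinity, so
\[\tag{2}
\forall k,k' \in H, \qquad f(hk)-f(hk') \to 0 \quad \text{as } h \to \infty .
\]
Let $A$ be a slice. For fixed $(g,s)$, (2) and dominated convergence give
\[
a_{hA}(g,s) = \int_A \big|f\big(h\chi(\omega gs)\big)-f\big(h\chi(\omega g)\big)\big| \dd m(\omega) \to 0 .
\]
By Lemma \ref{l-slice} the functions $a_{hA}$ are bounded in $\ell^r$, so they tend weakly to $0$. Therefore
\[
\int_A |E(h\omega)| \dd m(\omega) \;\leq\; \sum_{k,s}|\tau(k,s)|\,a_{hA}(k,s) \;\to\; 0 .
\]
As $Y$ has finite measure and is a countable union of slices, $E(h\,\cdot) \to 0$ in measure on $Y$. Also $F(hy)-f(h) = f(h\chi(y))-f(h) \to 0$ for every $y$, by (2).

\emph{Step 3: conclusion.} Let $\eps>0$. By Step 1, the set $N_h = \{|\widetilde F-f(h)|>\eps\}$ is $G$-invariant. Since $Y$ and $hY$ are both fundamental domains for $G$, one has $m(N_h \cap Y) = m(N_h \cap hY)$, and this tends to $0$ by Step 2. Consequently, for $h$ and $h'$ outside a finite set, some $y \in Y$ lies neither in $N_h$ nor in $N_{h'}$. Then $|f(h)-f(h')| \leq 2\eps$.
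\end{proof}

\section{Proof of Theorem \ref{t-quant}}\label{s-quant}

\begin{proof}[Proof of Theorem \ref{t-quant}]
Let $f:H \to [0,1]$ be given by Lemma \ref{l-bdd}, and let $r=p/\theta \geq p$. The differences of values of $f$ are at most $1$, so writing $k$ as a word in the generators gives
\[
L_{f,r}(k)^r \;\leq\; L_{f,p}(k)^p \;\leq\; \big(|k|\,\|\nabla f\|_{\ell^p}\big)^p .
\]
In other words $L_{f,r}(k) \leq \|\nabla f\|_{\ell^p}^\theta\,|k|^\theta$. Hence $K<\infty$ when $X$ is chosen as in Definition \ref{d-int}. Since $f$ has no limit at infinity, Proposition \ref{p-crit} shows that $\HH{r}(G) \neq 0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-L1}]
If neither group is virtually nilpotent, apply Theorem \ref{t-quant} in both directions. Virtually nilpotent groups have trivial reduced cohomology for all $p \in\, ]1,\infty[$ (see \cite[Theorem 3.2]{Go-trans}). It remains to see that if one group, say $H$, is virtually nilpotent, then so is the other. This is due to Bowen \cite[Appendix B]{Aus} for $\theta=1$, and to Delabie, Koivisto, Le Ma\^itre \& Tessera \cite{DKLMT} in general. Here is the argument.

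The cocycle identity and $\theta \leq 1$ give $\int_X|\alpha(x,g)|^\theta \dd m \leq C|g|$ for some $C$. Take a slice $A \subset X$ of positive measure and put $\rho=(2Cn/m(A))^{1/\theta}$. For $g \in B_n$, Markov's inequality shows that at least half of $Ag$ lies in $\bigcup_{|h| \leq \rho}hX$. The sets $Ag$ are disjoint, so
\[
|B_n|\,m(A) \leq 2\,m(X)\,\big|\{h \in H \mid |h| \leq \rho\}\big| .
\]
Thus $G$ has polynomial growth, and it is virtually nilpotent by Gromov's theorem \cite{Gro-pol}.
\end{proof}

\section{Proof of Theorems \ref{t-auto} and \ref{t-kazh}}\label{s-auto}

From now on $G$ has property (T). Two standard consequences will be used, see Bekka, de la Harpe \& Valette \cite[\S\S 1.1, 2.10 and 2.12]{BHV}. First, there is $\kappa>0$ such that, in every orthogonal representation $\pi$,
\[\tag{3}
\sum_{s \in S}\|\pi(s)v-v\|^2 \geq \kappa\|v\|^2 \qquad \text{if $v$ is orthogonal to the invariant vectors.}
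\]
Second, every conditionally negative definite function on $G$ has the form $\psi(g)=\|\pi(g)v-v\|^2$ (the Delorme--Guichardet theorem).

For a function $\psi$ and a finitely supported $\nu:G \to \rr$ of total mass zero, write
\[
Q_\psi(\nu) = -\sum_{g,g'}\nu(g)\nu(g')\,\psi(g^{-1}g') .
\]
A symmetric function $\psi$ with $\psi(e)=0$ is conditionally negative definite exactly when $Q_\psi \geq 0$. The next lemma says that an approximate version of this positivity, on a large ball, is already useful.

\begin{lem}\label{l-local}
For every $\delta>0$ there are integers $n \geq 1$ and $R \geq \max(n+1,1/\delta)$ with the following property. Let $\psi:B_{2R} \to \rr$ satisfy $0 \leq \psi(g)=\psi(g^{-1}) \leq |g|$. Assume that $Q_\psi(\nu) \geq -\|\nu\|_{\ell^1}^2/R$ for every $\nu$ of mass zero supported in $B_R$. Then
\[
\forall s \in S, \qquad Q_\psi(\lambda_sP^n-P^n) \leq \delta .
\]
\end{lem}
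\begin{proof}
Assume first that $\psi$ is conditionally negative definite on $G$, with $\psi(g) \leq |g|$. Write $\psi(g)=\|\pi(g)v-v\|^2$ with $v$ orthogonal to the invariant vectors. By (3), $\|v\|^2 \leq |S|/\kappa$. By (3) again, the positive operator $\pi(P)$ has norm at most $1-\kappa/(4|S|)$ on the orthogonal complement of the invariant vectors. So
\[
Q_\psi(\lambda_sP^n-P^n) = 2\,\big\|(\pi(s)-\mathrm{Id})\,\pi(P)^nv\big\|^2 \leq \frac{8|S|}{\kappa}\Big(1-\frac{\kappa}{4|S|}\Big)^{2n}.
\]
Fix $n$ so that the right-hand side is less than $\delta$. If the lemma failed for this $n$ and all large $R$, a subsequence of the counterexamples would converge pointwise as $R \to \infty$. The limit would be a conditionally negative definite function $\psi \leq |\cdot|$ with $Q_\psi(\lambda_sP^n-P^n) \geq \delta$ for some $s$, a contradiction.
\end{proof}

Let $X$, $H$ and $L$ be as in Theorem \ref{t-auto}. The \emph{tail} of a cocycle $\alpha$ is the non-increasing function
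\[
T_\alpha(t) := \sum_{s \in S} m\big\{x \in X \mid L(\alpha(x,s))>t\big\}.
\]
The heart of the proof is that a small tail can be halved, by a modification on a small set, at the cost of multiplying the threshold by a constant.

\begin{prop}\label{p-half}
There are constants $\eps_0>0$, $C>0$ and $M \geq 2$, depending only on $G$ and $S$, with the following property. If $t>0$, $0<\eps \leq \eps_0$ and $T_\alpha(t) \leq \eps$, then there is a measurable $w:X \to H$ such that
\[
m\{w \neq e\} \leq C\eps \qquad \text{and} \qquad T_{\alpha^w}(Mt) \leq \eps/2 .
\]
\end{prop}
\begin{proof}
Define $\delta$ by $2|S|\,(321+384|S|/\kappa)\,\delta=1$, and take $n$ and $R$ from Lemma \ref{l-local}. Put
\[
C=|B_R|, \qquad \eps_0=\frac{1}{2C}, \qquad J=RC^3, \qquad M=2^JR .
\]
Each $x \in X$ defines a pseudo-metric on $G$,
\[
d_x(g,g') = L\big(\alpha(x,g)^{-1}\alpha(x,g')\big),
\]
and the cocycle identity gives $d_{x \cdot k}(g,g')=d_x(kg,kg')$. Let $Z$ be the set of those $x$ for which $d_x(g,gs)>t$ for some $g \in B_R$ and $s \in S$. Then $m(Z) \leq C\eps \leq \frac12$. For $x \notin Z$, the $d_x$-diameter of $B_R$ is at most $2Rt$.

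\emph{Step 1: a gap in the distances.} Consider the $J$ disjoint intervals $]u,2u]$ with $u=2^jRt$ and $1 \leq j \leq J$. The values of $d_x$ on $B_R \times B_R$ meet none of them if $x \notin Z$, and at most $C^2$ of them if $x \in Z$. Hence there is such a $u$, with $2Rt \leq u \leq Mt$, for which the set
\[
I := \{x \mid u<d_x(g,g') \leq 2u \text{ for some } g,g' \in B_R\}
\]
satisfies
\[\tag{4}
m(I) \leq C^2m(Z)/J \leq \eps/R \leq \delta\eps .
\]
For $x \notin I$, the triangle inequality shows that ``$d_x(g,g') \leq u$'' is an equivalence relation on $B_R$. Its classes will be called the \emph{cells} of $x$.

\emph{Step 2: the random walks from neighbouring points see the same cells.} For any $x$ and any $\nu$ supported in $B_R$, put
\[
q_x(\nu) = \sum_{g,g' :\; d_x(g,g') \leq u}\nu(g)\nu(g') .
\]
One always has $|q_x(\nu)| \leq \|\nu\|_{\ell^1}^2$. For $x \notin I$, one has $q_x(\nu)=\sum_c\nu(c)^2$, where $c$ runs over the cells of $x$. In that case $\sqrt{q_x}$ is a semi-norm.

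For $g \in B_{2R}$, let $\psi(g)=\eps^{-1}m\{x \mid d_x(e,g)>u\}$. This function is symmetric, as $m$ is invariant. If $d_x(e,g)>u \geq 2Rt$, one of the $|g|$ edges of a fixed geodesic from $e$ to $g$ has $d_x$-length larger than $t$. So $\psi(g) \leq |g|$. For $\nu$ of mass zero supported in $B_R$, the invariance of $m$ and (4) give
\[
Q_\psi(\nu) = \frac1\eps\int_X q_x(\nu) \dd m(x) \;\geq\; -\frac{m(I)}{\eps}\,\|\nu\|_{\ell^1}^2 \;\geq\; -\frac{\|\nu\|_{\ell^1}^2}{R} .
\]
Thus Lemma \ref{l-local} applies. The measure $\nu_s=\lambda_sP^n-P^n$ is supported in $B_R$ and has $\ell^1$-norm at most $2$, so
\[\tag{5}
\int_{X \setminus I} q_x(\nu_s) \dd m(x) \;\leq\; \delta\eps+4\,m(I) \;\leq\; 5\delta\eps .
\]

\emph{Step 3: there is usually a majority.} Let $\phi(x)=1-\sqrt{q_x(P^n)} \in [0,1]$. Since $q_{x \cdot s}(P^n)=q_x(\lambda_sP^n)$, one has $|\phi(x \cdot s)-\phi(x)|^2 \leq q_x(\nu_s)$ for $x \notin I$. By (4) and (5),
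\[
\int_X|\phi(x \cdot s)-\phi(x)|^2 \dd m(x) \leq 6\delta\eps .
\]
The function $\phi$ vanishes outside $Z$ and $m(Z) \leq \frac12$. By the Cauchy--Schwarz inequality, its variance is at least $\frac12\|\phi\|_{L^2}^2$. The action is ergodic, so (3) applies to $\phi-\int\phi \dd m$ in $L^2(X)$ and yields $\|\phi\|_{L^2}^2 \leq 12|S|\delta\eps/\kappa$. Therefore the set $W=\{x \mid q_x(P^n)<\frac{9}{16}\}=\{\phi>\frac14\}$ satisfies
\[\tag{6}
m(W) \leq 192\,|S|\,\delta\eps/\kappa .
\]

\emph{Step 4: the vote.} Order $B_n$, with $e$ first. Let $\sigma(x)$ be the first $k \in B_n$ which maximises $P^n\{g \mid d_x(k,g) \leq u\}$. This maximum is at least $q_x(P^n)$, which is the $P^n$-average over $k$ of the same quantity. Put $w(x)=\alpha(x,\sigma(x))$. For $x \notin Z$ one has $\sigma(x)=e$, whence $m\{w \neq e\} \leq C\eps$. By the cocycle identity,
\[
L\big(\alpha^w(x,s)\big) = d_x\big(\sigma(x),\,s\,\sigma(x \cdot s)\big).
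\]

Assume that this length exceeds $u$, while $x \notin I$, $x \notin W$ and $x \cdot s \notin W$. Then the points $\sigma(x)$ and $s\sigma(x \cdot s)$ of $B_R$ lie in two distinct cells $c$ and $c'$ of $x$. By the choice of $\sigma$,
\[
P^n(c) \geq \tfrac{9}{16} \qquad \text{and} \qquad \lambda_sP^n(c') = P^n\{g \mid d_{x \cdot s}(\sigma(x \cdot s),g) \leq u\} \geq \tfrac{9}{16}.
\]
So $\lambda_sP^n(c) \leq \frac{7}{16}$, and $q_x(\nu_s) \geq \nu_s(c)^2 \geq \frac1{64}$. By (5), such points $x$ form a set of measure at most $320\,\delta\eps$. Adding the exceptional sets bounded in (4) and (6),
\[
T_{\alpha^w}(Mt) \leq T_{\alpha^w}(u) \leq |S|\,\big(320+1+384|S|/\kappa\big)\,\delta\eps = \eps/2 . \qedhere
\]
\end{proof}

The proposition gives no control on the lengths which exceed $Mt$ after the modification. None is needed, since they are dealt with at the later stages.

\begin{proof}[Proof of Theorem \ref{t-auto}]
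Choose $t_0>0$ with $T_\alpha(t_0) \leq \eps_0$. Starting from $\alpha_0=\alpha$, Proposition \ref{p-half} produces maps $w_k$ and cocycles $\alpha_{k+1}=\alpha_k^{w_k}$ with
\[
T_{\alpha_k}(M^kt_0) \leq 2^{-k}\eps_0 \qquad \text{and} \qquad m\{w_k \neq e\} \leq C\,2^{-k}\eps_0 .
\]
By the Borel--Cantelli lemma, the product $w=w_0w_1w_2\cdots$ has almost everywhere finitely many non-trivial factors. Let $\alpha'=\alpha^w$. One has $\alpha'(x,s)=\alpha_k(x,s)$ unless $w_i(x) \neq e$ or $w_i(x \cdot s) \neq e$ for some $i \geq k$. Hence
\[
\forall k \geq 0, \qquad T_{\alpha'}(M^kt_0) \leq (1+4C|S|)\,2^{-k}\eps_0 .
\]
It follows that $L(\alpha'(\cdot,s))^\theta$ is integrable for $s \in S$ as soon as $M^\theta<2$. Any such $\theta>0$ is less than $1$, so $L^\theta$ is subadditive, and the cocycle identity extends the conclusion to all $g \in G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-kazh}]
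Take an ergodic coupling, and apply Theorem \ref{t-auto} to its cocycle $\alpha$ and to the word length of $H$. Passing to a cohomologous cocycle amounts to changing the fundamental domain $X$. So the coupling is $L^{\theta(G)}$ from $G$ to $H$. As $H$ has property (T) too, it is $L^{\theta(H)}$ from $H$ to $G$.

If $G$ is finite then so is $H$, and both have trivial cohomology. Otherwise both groups are non-amenable, and Theorem \ref{t-quant} applies in both directions.
\end{proof}

\section{Examples}\label{s-ex}

In the main family of groups with non-trivial cohomology, Proposition \ref{p-crit} gives more than Theorem \ref{t-quant}: the moment which is needed decreases as the exponent grows.

\begin{exa}\label{ex-floyd}
Let $0<\beta<1$, and give the edge of the Cayley graph of $H$ joining $h$ to $h'$ the length $\beta^{\min(|h|,|h'|)}$. The points added by metric completion form the Floyd boundary. Assume that it has at least three points. For a suitable $\beta$, this holds for non-elementary hyperbolic and relatively hyperbolic groups (Gerasimov \cite{Ger}). It forces $H$ to be non-amenable (Karlsson \cite{Kar}), so that no group measure equivalent to $H$ is virtually nilpotent.

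Let $D$ be the exponent of convergence of the series $\sum_h\beta^{r|h|}$, and let $f$ be the distance to a point of the boundary. The function $f$ is bounded and has no limit at infinity. Given $r>\max(D,1)$, choose $\eta>0$ with $(1-\eta)r>D$. Let $k_0=e,k_1,\ldots,k_{|k|}=k$ be a geodesic of the word metric. For any $h$, at most $2j+1$ of the points $hk_i$ have word length at most $j$. So $\sum_i\beta^{\eta|hk_i|}$ is bounded independently of $h$ and $k$, and
\[
|f(hk)-f(h)| \;\leq\; 2\sum_i\beta^{|hk_i|} \;\leq\; C_1\max_i\beta^{(1-\eta)|hk_i|} .
\]
Summing the $r$-th powers over $h$ gives $L_{f,r}(k)^r \leq C_2(|k|+1)$. By Proposition \ref{p-crit}, a coupling which is $L^{1/r}$ from $G$ to $H$ suffices for $\HH{r}(G) \neq 0$. In particular, a coupling which is $L^\theta$ from $G$ to $H$, with $\theta \leq 1$, gives $p(G) \leq \max(D,1/\theta)$. \hfill $\Diamond$
\end{exa}

\begin{exa}
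By Theorem \ref{t-kazh} and Example \ref{ex-floyd}, every group measure equivalent to a non-elementary relatively hyperbolic Kazhdan group has non-trivial $\ell^p$-cohomology for all large $p$. Such Kazhdan groups are abundant: every finitely generated group embeds in one, by the common quotient theorem of Arzhantseva, Minasyan \& Osin \cite{AMO}.

Theorem \ref{t-kazh} also applies to any two lattices, uniform or not, in a locally compact second countable group with property (T). If one of them has a finite critical exponent, so does the other. \hfill $\Diamond$
\end{exa}

The last example shows that the conclusion of Theorem \ref{t-auto} characterises property (T).

\begin{exa}\label{ex-conv}
Let $G$ be finitely generated, without property (T). By Robertson \& Steger \cite{RS}, $G$ has a measure preserving action on a standard $\sigma$-finite space $(\Xi,\mu)$ with a subset $U$ such that $\mu(gU \,\Delta\, U)$ is finite for all $g$, but unbounded. For $k \geq 1$, choose $g_k$ with $\mu(g_kU \,\Delta\, U) \geq 4^k$, and distinct integers $z_k \geq \exp|g_k|$. Let $\gamma$ be the probability measure on $\zz$ giving mass $2^{-k-1}$ to each of $\pm z_k$.

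Let $(X,m)$ be the Poisson point process of intensity $\mu \otimes \gamma$ on $\Xi \times \zz$, with the action $x \cdot g=g^{-1}x$. The finite sums
\[
\alpha(x,g) = \sum_{(\xi,z) \in x} z\,\big(\un_{gU}(\xi)-\un_U(\xi)\big)
\]
define a cocycle with values in $\zz$. The contribution of the marks $\pm z_k$ to $\alpha(\cdot,g_k)$ is independent of the rest of the sum. It is $z_k$ times a continuous time simple random walk on $\zz$, at a time at least $2^k$. So the probability that $|\alpha(x,g_k)|<z_k/2$ is $O(2^{-k/2})$. Almost surely,
\[
|\alpha(x,g_k)| \geq \tfrac12\exp|g_k| \qquad \text{for all large } k,
\]
and one may pass to an ergodic component on which this still holds.

A cocycle $\alpha'$ with a moment of order $\theta \in\, ]0,1]$ satisfies $\int|\alpha'(x,g)|^\theta \dd m = O(|g|)$. If $\alpha$ were cohomologous to such a cocycle on this component, then $\exp(-|g_k|)\,\alpha(\cdot,g_k)$ would tend to $0$ in measure, which is not the case. \hfill $\Diamond$
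\end{exa}

\begin{thebibliography}{99}\small

\bibitem{AMO} G.~Arzhantseva, A.~Minasyan and D.~Osin, The SQ-universality and residual properties of relatively hyperbolic groups, \emph{J. Algebra} \textbf{315} (2007), 165--177.

\bibitem{Aus} T.~Austin, Integrable measure equivalence for groups of polynomial growth (with an appendix by L.~Bowen), \emph{Groups Geom. Dyn.} \textbf{10} (2016), 117--154.

\bibitem{BFS} U.~Bader, A.~Furman and R.~Sauer, Integrable measure equivalence and rigidity of hyperbolic lattices, \emph{Invent. Math.} \textbf{194} (2013), 313--379.

\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{BP} M.~Bourdon and H.~Pajot, Cohomologie $\ell_p$ et espaces de Besov, \emph{J. Reine Angew. Math.} \textbf{558} (2003), 85--108.

\bibitem{Das} K.~Das, Invariance of non-vanishing of first $l^p$-cohomology under $L^q$-measured equivalence, arXiv:1810.05991.

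\bibitem{DKLMT} T.~Delabie, J.~Koivisto, F.~Le Ma\^itre and R.~Tessera, Quantitative measure equivalence between amenable groups, \emph{Ann. H. Lebesgue} \textbf{5} (2022), 1417--1487.

\bibitem{FM} D.~Fisher and G.~Margulis, Almost isometric actions, property (T), and local rigidity, \emph{Invent. Math.} \textbf{162} (2005), 19--80.

\bibitem{Fur} A.~Furman, Gromov's measure equivalence and rigidity of higher rank lattices, \emph{Ann. of Math.} \textbf{150} (1999), 1059--1081.

\bibitem{Gab} D.~Gaboriau, Invariants $\ell^2$ de relations d'\'equivalence et de groupes, \emph{Publ. Math. IH\'ES} \textbf{95} (2002), 93--150.

\bibitem{Ger} V.~Gerasimov, Floyd maps for relatively hyperbolic groups, \emph{Geom. Funct. Anal.} \textbf{22} (2012), 1361--1399.

\bibitem{Go-trans} A.~Gournay, Vanishing of $\ell^p$-cohomology and transportation cost, \emph{Bull. London Math. Soc.} \textbf{46} (2014), 481--490; with an erratum and addendum, arXiv:1207.0451.

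\bibitem{Go-bnd} A.~Gournay, Boundary values, random walks and $\ell^p$-cohomology in degree one, \emph{Groups Geom. Dyn.} \textbf{9} (2015), 1153--1184.

\bibitem{Go-new} A.~Gournay, Transport problems and reduced $\ell^p$-cohomology in degree one, arXiv:2612.42940.

\bibitem{Gro-pol} M.~Gromov, Groups of polynomial growth and expanding maps, \emph{Publ. Math. IH\'ES} \textbf{53} (1981), 53--73.

\bibitem{Gro} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. \textbf{182}, Cambridge University Press, 1993.

\bibitem{HS} I.~Holopainen and P.~M.~Soardi, $p$-harmonic functions on graphs and manifolds, \emph{Manuscripta Math.} \textbf{94} (1997), 95--110.

\bibitem{Kar} A.~Karlsson, Free subgroups of groups with nontrivial Floyd boundary, \emph{Comm. Algebra} \textbf{31} (2003), 5361--5376.

\bibitem{Kun} G.~Kun, On sofic approximations of property (T) groups, arXiv:1606.04471.

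\bibitem{MdlS} A.~Marrakchi and M.~de la Salle, Isometric actions on $L_p$-spaces: dependence on the value of $p$, arXiv:2001.02490.

\bibitem{OW} D.~Ornstein and B.~Weiss, Ergodic theory of amenable group actions I: the Rohlin lemma, \emph{Bull. Amer. Math. Soc.} \textbf{2} (1980), 161--164.

\bibitem{RS} G.~Robertson and T.~Steger, Negative definite kernels and a dynamical characterization of property (T) for countable groups, \emph{Ergodic Theory Dynam. Systems} \textbf{18} (1998), 247--253.

\bibitem{Sha} Y.~Shalom, Rigidity of commensurators and irreducible lattices, \emph{Invent. Math.} \textbf{141} (2000), 1--54.

\bibitem{Woe} W.~Woess, \emph{Random walks on infinite graphs and groups}, Cambridge University Press, 2000.

\bibitem{Zim} R.~J.~Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
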